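\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pt}{\partial_t}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\og}{\overline{g}}
\newcommand{\on}{\overline{\nabla}}

\begin{document}

\begin{abstract}
We show that the Ricci flow can perform any Dehn filling instantaneously. Every Dehn filling of a hyperbolic $n$-manifold with toral cusps, $n\ge3$, carries a smooth Ricci flow whose initial value is the complete cusped metric. Consequently, the uniqueness theorem for 3d Ricci flow through singularities fails for complete manifolds, even for hyperbolic manifolds of finite volume. In dimension 3, if the slopes are long and have comparable lengths, the flow is smooth for all positive times and converges after rescaling to a hyperbolic metric on the filled manifold.
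\end{abstract}

\title[Dehn filling by Ricci flow]{Dehn filling by Ricci flow and non-uniqueness of singular Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results}

The Ricci flow of a closed 3-manifold has a canonical continuation past its singularities. Building on the work of Hamilton and Perelman \cite{Ham,Per}, Kleiner and Lott \cite{KL} constructed such a continuation, the singular Ricci flow, and Bamler and Kleiner \cite{BK} proved that it is determined by the initial metric.

On a complete non-compact manifold a smooth complete Ricci flow need not exist, even for a short time \cite{Pea}. However, Lai \cite{Lai} proved that every complete orientable 3-manifold is the initial time-slice of a generalized singular Ricci flow, obtained as a limit of singular Ricci flows of closed manifolds. This raises the question of which complete manifolds determine their flow. Hyperbolic manifolds of finite volume are the first case to test. For such a manifold $(X^n,h)$, the expanding flow $(1+2(n-1)t)h$ is the only complete Ricci flow of bounded curvature starting from $h$ \cite{CZ}, and it is dynamically stable for $n\ge3$ \cite{Bam2}.

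In this paper we construct another flow out of $(X,h)$ for each Dehn filling of $X$. We always fill all the cusps, and we regard $X$ as the complement of the cores in the resulting closed manifold.

\begin{theorem}\label{t:fill}
Let $(X,h)$ be a complete non-compact hyperbolic $n$-manifold of finite volume, $n\ge3$, whose cusp cross-sections are tori. Let $M$ be any Dehn filling of $X$. Then there is a smooth Ricci flow $g(t)$, $t\in(0,T]$, on $M$ such that $|\Rm|\le Ct^{-2}$, and $g(t)\to h$ smoothly on compact subsets of $X$ as $t\searrow0$.
\end{theorem}

There is no condition on the slopes. The exponent $2$ cannot be lowered, because otherwise Hamilton's distance distortion estimate \cite[Section 17]{Ham} would bound the diameter of $g(t)$ as $t\searrow0$. In dimension 3 we obtain the following answer to the uniqueness question.

\begin{theorem}\label{t:nonunique}
Every complete non-compact orientable hyperbolic 3-manifold $X$ of finite volume is the initial time-slice of infinitely many pairwise non-isometric generalized singular Ricci flows. For each Dehn filling $M$ of $X$, one of them has time-slices diffeomorphic to $M$ at all small positive times.
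\end{theorem}

By a theorem of Myers \cite{My}, every closed orientable 3-manifold occurs as such an $M$. For example, the figure-eight knot complement can turn into the 3-sphere instantly.

For long slopes, the flow joins the cusped hyperbolic metric to a closed one. In the next statement, slopes are measured on a fixed system of disjoint cusp cross-sections.

\begin{theorem}\label{t:long}
Let $X$ be as in Theorem \ref{t:nonunique} and let $\Lambda\ge1$. There is $L_0=L_0(X,\Lambda)$ such that the following holds. If the lengths of all filling slopes lie in $[L,\Lambda L]$ for some $L\ge L_0$, then the flow in Theorem \ref{t:fill} can be chosen to be smooth for all $t\in(0,\infty)$, with $(1+4t)^{-1}g(t)$ converging smoothly to a hyperbolic metric on $M$ as $t\to\infty$.
\end{theorem}

If $X$ has one cusp, this applies to all but finitely many slopes. The existence of the limit metric is Thurston's hyperbolic Dehn surgery theorem \cite{Th}, which our proof does not use. Elliptic constructions of this metric, and of its Einstein analogues in higher dimensions, are given in \cite{And,Bam1,HJ}. We do not prove that a filling determines its flow, and we do not know whether the comparability of the slopes can be dropped.

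The closest earlier result is Topping's construction of contracting cusps on surfaces \cite{Top}, whose curvature was shown to be of order $t^{-2}$ by Topping and Yin \cite{TY}. See \cite{CLS} for K\"ahler analogues. The product of Topping's flow with a circle already contracts the cusps of a 3-manifold, but this only applies to product metrics. In these works the flow reduces to a scalar equation with a comparison principle. No such reduction is available for a hyperbolic manifold of dimension $n\ge3$.

We first construct a model flow on $\RR^2\times\RR^{n-2}$, as a limit of flows of cusps that are capped off further and further out. The main point is an inequality between the length of a meridian circle and the area of the disk it bounds (Lemma \ref{l:area}). It forces the cap to have width of order at least $t$ at small times $t$, however thin it was initially. The cap is then at distance at least of order $\log(1/t)$ from the thick part, so its effect there is smaller than $e^{-N/t}$ for every $N$. This outweighs the factor $e^{C/t}$ by which curvature of order $t^{-2}$ can amplify errors, and allows us to glue the model into $X$. The scheme of gluing in a model and correcting by the Ricci-DeTurck flow was used for conical singularities by Gianniotis and Schulze \cite{GS}. The last step in the proof of Theorem \ref{t:long} is an $L^2$-stability argument in the manner of Ye \cite{Ye}.

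The paper is organized as follows. Section \ref{s:pre} fixes notation and recalls the results we need. Section \ref{s:prep} contains the estimates for capped cusps, and in Section \ref{s:model} we pass to the limit. Theorems \ref{t:fill} and \ref{t:nonunique} are proved in Section \ref{s:glue}, and Theorem \ref{t:long} in Section \ref{s:long}.

\section{Preliminary}\label{s:pre}

\subsection{Dehn filling}\label{ss:dehn}
Put $m=n-2$ and $S^1=\RR/2\pi\mathbb{Z}$, and let
\[
h_0=dr^2+e^{2r}(d\theta^2+|dz|^2),\qquad (r,\theta,z)\in\RR\times S^1\times\RR^m .
\]
Fix disjoint closed cusp neighborhoods in $X$, bounded by flat tori $T_i$. A slope is a primitive element of $\pi_1(T_i)$. Choose one for each $i$, let $L_i$ be its length, and put $r_i=\log(L_i/2\pi)$. The $i$-th cusp is then the quotient of $(\{r\le r_i\},h_0)$ by a group $\Gamma_i\cong\mathbb{Z}^m$ of translations of $S^1\times\RR^m$, which projects isomorphically onto a lattice in $\RR^m$. The $\theta$-circle represents the slope. The Dehn filling $M$ is obtained by viewing $\RR\times S^1$ as a punctured plane, with the puncture at $r=-\infty$, and adding the cores $(\{0\}\times\RR^m)/\Gamma_i$.

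\subsection{The normalized Ricci flow}
For a metric $g$ we write
\[
E=\Ric+(n-1)g,\qquad u=\operatorname{tr}E=R+n(n-1).
\]
Unless stated otherwise, a flow is a solution of the normalized equation
\begin{equation}\label{e:flow}
\pt g=-2E .
\end{equation}
Then $e^{2(n-1)t}g(t)$ is a Ricci flow in the time $\tau$ given by $1+2(n-1)\tau=e^{2(n-1)t}$. Under \eqref{e:flow},
\begin{equation}\label{e:u}
\pt u=\Delta u+2|E|^2-2(n-1)u,\qquad \pt\, dV=-u\,dV .
\end{equation}
We use Shi's existence theorem and derivative estimates \cite{Shi}, and the uniqueness theorem of \cite{CZ}, for complete flows of bounded curvature.

\subsection{The Ricci-DeTurck flow}\label{ss:deturck}
Let $\og(t)$ be a smooth family of metrics on a closed manifold, and put $Z=\pt\og+2E(\og)$. The Ricci-DeTurck equation with this background is
\begin{equation}\label{e:deturck}
\pt g=-2E(g)+\mathcal{L}_Vg,\qquad V^c=g^{ab}(\Gamma_{ab}^c-\overline{\Gamma}{}_{ab}^c).
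\end{equation}
Pulling back a solution by the flow of $-V$ gives a solution of \eqref{e:flow}. Let $k=g-\og$, and take norms with respect to $\og$. If $|k|\le\frac12$, then
\[
\big|\pt k-g^{ab}\on_a\on_bk+Z\big|\le C(1+|\overline{\Rm}|)|k|+C|\on k|^2 .
\]
So there is $\epsilon_n>0$ such that, as long as $|k|\le\epsilon_n$,
\begin{equation}\label{e:k}
(\pt-g^{ab}\on_a\on_b)|k|^2\le C(1+|\overline{\Rm}|+|Z|)|k|^2+2|Z||k| .
\end{equation}
Under the same condition the solution can be continued, and it satisfies the usual interior estimates. That is, if $\ell\le1$ and $|\on^j\overline{\Rm}|+|\on^jZ|\le C_j\ell^{-2-j}$ on $[t-\ell^2,t]$ for all $j$, then $|\on^jk|\le C'_j\ell^{-j}$ at time $t$. These are the Bernstein estimates of \cite{Shi,Sim}. They need no bound on the injectivity radius, and the time dependence of $\og$ only adds lower order terms.

\subsection{Singular Ricci flows}
We refer to \cite{KL,BK} for Ricci flow spacetimes and canonical neighborhoods. In this subsection flows are not normalized. A worldline is an integral curve of the time vector field. We denote by $r_{\Rm}(P)$ the supremum of all $r$ such that $B(P,r)$ is relatively compact in its time-slice and $|\Rm|\le r^{-2}$ on it.

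\begin{defn}[{\cite[Section 7]{Lai}}]\label{d:gsrf}
A Ricci flow spacetime $\M$ is a generalized singular Ricci flow if it has the following properties.
\begin{enumerate}
\item The initial time-slice is complete and orientable.
\item The Hamilton-Ivey estimate holds in the form that is valid for every Ricci flow on a closed 3-manifold starting at time $0$.
\item Curves of finite length in a time-slice, and forward worldlines on bounded time intervals, have endpoints if $R$ is bounded above along them. Backward worldlines have endpoints if $r_{\Rm}$ is bounded away from zero along them.
\item Every point is joined to the initial time-slice by finitely many backward worldline segments and paths in time-slices.
\item For every compact worldline segment $P(t)$ and all $A,\epsilon>0$, there is $r>0$ such that the $\epsilon$-canonical neighborhood assumption holds below scale $r$ on the balls $B(P(t),A)$.
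\end{enumerate}
\end{defn}

Every closed orientable Riemannian 3-manifold has a unique singular Ricci flow, which extends the smooth flow \cite{KL,BK} and has these five properties \cite[Section 7]{Lai}.

\section{Preparatory results}\label{s:prep}

\subsection{Doubly warped flows}
A metric on $\RR^2\times\RR^m$ that is invariant under $O(2)\times\operatorname{Isom}(\RR^m)$ has the form
\[
g=ds^2+a^2d\theta^2+b^2|dz|^2,
\]
where $s$ is the distance to the axis $\{0\}\times\RR^m$, and $a,b$ are functions of $s$. We put
\begin{gather*}
p=a_s,\qquad x=\frac{a_s}{a},\qquad q=\frac{b_s}{b},\qquad \sigma=x-q,\qquad \rho=\log b,\qquad w=\log\frac ba,\\
H=x+mq,\qquad S=x^2+mq^2,\qquad A=ab^m,\qquad \mu=\int_0^sa\,ds .
\end{gather*}
On the axis $a=q=0$ and $p=1$, and we denote the value of $b$ there by $b_0$. The curvature operator is diagonal, with sectional curvatures
\begin{equation}\label{e:sec}
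K_{s\theta}=-x_s-x^2=-\frac{p_s}{a},\qquad K_{sz}=-q_s-q^2,\qquad K_{\theta z}=-xq,\qquad K_{zz'}=-q^2 .
\end{equation}
Hence
\begin{equation}\label{e:scal}
\begin{split}
u&=n(n-1)-2H_s-H^2-S\\
&=-2(\sigma_s+\sigma^2)-2n\sigma q-2(n-1)q_s+n(n-1)(1-q^2).
\end{split}
\end{equation}
On functions of $s$ we have $\Delta=\partial_s^2+H\partial_s$. Equation \eqref{e:flow} reads
\begin{equation}\label{e:system}
(\pt-\Delta)\log a=(\pt-\Delta)\log b=-(n-1),\qquad \pt\, ds=(H_s+S-(n-1))\,ds,
\end{equation}
where $\pt$ is always taken at a fixed point of the manifold. Differentiating in $s$, we get
\begin{equation}\label{e:kappa}
(\pt-\Delta)f=(n-1-S)f\qquad\text{for } f=x,\ q,\ \sigma .
\end{equation}

We also use the operator $\mathcal{D}=\pt-\Delta+2x\partial_s=\pt-\partial_s^2-(mq-x)\partial_s$. By \eqref{e:system},
\[
a_t=p_s+mqp-(n-1)a,\qquad \mu_t=2(p-1)+maq+\int_0^s(mq^2-2(n-1))\,a\,ds .
\]
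Therefore
\begin{equation}\label{e:D}
\begin{gathered}
\mathcal{D}a=\frac{p^2}{a}-(n-1)a,\qquad \mathcal{D}p=-mq^2p,\\
\mathcal{D}\mu=2(p-1)+\int_0^s(mq^2-2(n-1))\,a\,ds .
\end{gathered}
\end{equation}

\subsection{Capped cusps}
Fix a smooth concave function $\alpha$ on $[0,\infty)$ which equals $\sin$ on $[0,1]$, equals a constant $\alpha_\infty$ on $[2,\infty)$, and satisfies $-\alpha''\ge c\alpha'$ on $[1,2]$ for some $c>0$. For instance, take $\alpha''<0$ on $(0,2)$ and $\alpha'(\xi)=e^{-1/(2-\xi)}$ for $\xi$ slightly less than $2$. Fix also a smooth non-decreasing function $\psi$ which is $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$. For small $\epsilon>0$ define an initial metric by
\[
b(s)=\epsilon\alpha_\infty\exp\Big(\int_0^s\psi(s'/\epsilon)\,ds'\Big),\qquad a(s)=\frac{\alpha(s/\epsilon)}{\alpha_\infty}\,b(s).
\]
It is smooth and complete, and on $\{s\ge2\epsilon\}$ it equals $h_0$ with $r=\rho$. We have $q=\psi$ and $\sigma=\alpha'/(\epsilon\alpha)$, so \eqref{e:scal} gives
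\[
u\ge\frac{2}{\epsilon^2\alpha}\big(-\alpha''-\epsilon n\alpha'\psi-\epsilon(n-1)\alpha\psi'\big)\ge0
\]
for small $\epsilon$. Also $x\ge1$ everywhere, so that $\mu\le a$. Finally,
\begin{equation}\label{e:initial}
p\le C+a,\qquad \int_0^\infty wA\,ds\le C\epsilon^2b_0^m .
\end{equation}

Let $g_\epsilon(t)$, $t\in[0,T_\epsilon)$, be the maximal complete flow from this metric with bounded curvature on compact time intervals. By uniqueness it keeps its symmetries. In the statements below, constants are independent of $\epsilon$.

We will apply the maximum principle on $\{s>0\}$, and we first explain why spatial infinity causes no difficulty. Fix $\epsilon$ and a compact time interval. The metrics are uniformly equivalent there, so $b\to\infty$ as $s\to\infty$, and $w$ is bounded for $s\ge1$. By the Riccati equations in \eqref{e:sec}, so are $x$ and $q$. Thus all the quantities we consider are $O(b)$ at infinity. On the other hand, $(\pt-\Delta)b^2$ and $\mathcal{D}b^2$ are bounded below by a constant multiple of $b^2$. The coefficients of the zeroth order terms on the right-hand sides of our inequalities are bounded above. So adding a small multiple of $e^{Ct}b^2$ reduces each application to a bounded region.

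\begin{lem}\label{l:signs}
Along $g_\epsilon(t)$ we have
\[
0\le q\le1,\qquad \sigma\ge0,\qquad w\ge0,\qquad u\ge0,\qquad 0\le p\le C+e^{(n-1)t}a .
\]
\end{lem}

\begin{proof}
These inequalities hold at $t=0$. At the axis $q=0$, while $\sigma$ and $w$ tend to $+\infty$. So $q,\sigma,w\ge0$ by \eqref{e:kappa} and \eqref{e:system}. It follows that $p\ge0$ and $S\ge(n-1)q^2$. Hence $(\pt-\Delta)q\le(n-1)(1-q^2)q$, which gives $q\le1$. This is the gradient bound for warping functions used in \cite{LS}. The bound on $u$ follows from \eqref{e:u}. The last bound follows from \eqref{e:initial} and $\mathcal{D}p\le0\le\mathcal{D}(e^{(n-1)t}a)$, since $p=1$ on the axis.
\end{proof}

The next lemma is our main estimate. Put
\[
\lambda(t)=\tfrac2n(1-e^{-nt}),\qquad\text{so that}\qquad \lambda'+n\lambda=2 .
\]

\begin{lem}[Length-area inequality]\label{l:area}
Along $g_\epsilon(t)$ we have $a\ge\mu+\lambda(1-p)$. In particular, for $t>0$,
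\begin{equation}\label{e:width}
p\ge1-\frac a\lambda,\qquad a\ge\lambda(1-e^{-s/\lambda}).
\end{equation}
\end{lem}

\begin{proof}
The function $Q=a-\mu-\lambda(1-p)$ is non-negative at $t=0$ and vanishes on the axis. Since $q\le1$ and $m-2(n-1)=-n$, we have $\mathcal{D}\mu\le2(p-1)-n\mu$. So \eqref{e:D} gives
\[
(\mathcal{D}+n)Q\ge\frac{p^2}{a}+a+(2-\lambda'-n\lambda)(1-p)-m\lambda p\ge(2-m\lambda)p\ge0 .
\]
Hence $Q\ge0$. Dropping $\mu$ gives the first inequality in \eqref{e:width}, and integrating it in $s$ gives the second.
\end{proof}

\begin{lem}[Curvature bound]\label{l:curv}
We have $T_\epsilon=\infty$, and $|\nabla^j\Rm|\le C_j\lambda^{-2-j}$ for all $t>0$ and $j\ge0$.
\end{lem}

\begin{proof}
By Shi's estimates it suffices to bound $\lambda^2|\Rm|$ for $t<T_\epsilon$. Suppose there is no such bound. Then there are flows $g_{\epsilon_i}$ and points $(P_i,t_i)$ at which $\lambda^2|\Rm|$ tends to infinity and is at least half of its supremum over the times $[0,t_i]$. Put $Q_i=|\Rm|(P_i,t_i)$. Since $\lambda$ is concave, $|\Rm|\le8Q_i$ on $[t_i/2,t_i]$. Since $\lambda\le\min\{2t,1\}$, both $Q_i$ and $Q_it_i$ tend to infinity. So the metrics $Q_ig_{\epsilon_i}(t_i)$ have uniformly bounded $|\Rm|$ and $|\nabla\Rm|$.

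From now on all quantities refer to these rescaled metrics, and $o(1)$ is uniform in $s$. Lemmas \ref{l:signs} and \ref{l:area} give
\[
0\le q\le o(1),\qquad x\ge0,\qquad R\ge-o(1),\qquad p\ge1-o(1)\,a .
\]
The function $K_{sz}=-q_s-q^2$ is uniformly Lipschitz in $s$, and its integral over any interval of length at most $1$ is $o(1)$. Hence $K_{sz}=o(1)$ and $q\le o(1)\min\{s,1\}$. The curvature bound gives $x\le C(1+s^{-1})$, so $K_{\theta z}=o(1)$ as well. Thus $K=K_{s\theta}$ equals $R/2+o(1)$, and $K\ge-o(1)$. Since $|\Rm|(P_i)=1$, there is $c>0$ such that $K\ge c$ on $[s_i,s_i+c]$, where $s_i=s(P_i)$.

Suppose $s_i\to\infty$ along a subsequence. Then $x_s+x^2\le o(1)$ gives $x(s_i)\le o(1)$. Since $x_s\le-c$ on $[s_i,s_i+c]$, this contradicts $x\ge0$.

So $s_i$ is bounded. Then $a_{ss}=-Ka$ shows that $a$ is bounded and $p\le1+o(1)$ on $[0,s_i+c]$. Hence $p=1+o(1)$ and $a=s+o(1)$ on this interval. This contradicts $p_s\le-ca$ on $[s_i,s_i+c]$.
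\end{proof}

The next two lemmas show that the cap does not advance too fast, and that it has little effect ahead of itself.

\begin{lem}[Position of the cap]\label{l:position}
For all $t$,
\begin{equation}\label{e:W}
\int_0^\infty wA\,ds\le C\epsilon^2b_0(0)^m+\int_0^tb_0(t')^m\,dt' .
\end{equation}
Moreover, for each $T$ there is $C_T$ such that $b_0(t)\le C_T\sqrt{t+\epsilon^2}$ on $[0,T]$.
\end{lem}

\begin{proof}
Fix a point $P$ off the axis. We have $\pt w=\Delta w=-A^{-1}(A\sigma)_s$, and $A\sigma\to b_0^m$ at the axis. So
\[
\frac{d}{dt}\int_0^{s(P)}wA\,ds=b_0^m-(A\sigma)(P)-\int_0^{s(P)}uwA\,ds\le b_0^m .
\]
Integrating in time, using \eqref{e:initial} and letting $P$ go to infinity, we get \eqref{e:W}.

It suffices to prove the second assertion at times $t$ with $b_0(t)=\max_{[0,t]}b_0$. Where $a\le b_0/e$ we have $w\ge1$. Also $b\ge b_0$ and $p\le C_T(1+a)$ everywhere. Dividing \eqref{e:W} by $b_0(t)^m$, we obtain
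\[
C\epsilon^2+t\ge\int_{\{a\le b_0/e\}}a\,ds\ge\frac1{C_T}\int_0^{b_0/e}\frac{a\,da}{1+a}.
\]
This implies the assertion.
\end{proof}

\begin{lem}[Gaussian estimate]\label{l:gauss}
Let $t_1>0$, and suppose $\log b_0\le\beta$ on $[0,t_1]$. Then at time $t_1$,
\[
\sigma+(1-q)\le Ce^{Ct_1}\exp\Big(-\frac{(\rho-\beta-1)^2}{4t_1}\Big)\qquad\text{on }\{\rho\ge\beta+1\}.
\]
\end{lem}

\begin{proof}
Put $y=\rho-\beta-\frac12$. For $t\le t_1$ the region $\{y>0\}$ avoids the axis, and at $t=0$ we have $\sigma=0$ and $q=1$ on it. Note that $|\nabla y|\le1$ and $(\pt-\Delta)y=-(n-1)$. Since $S\ge\sigma^2$,
\[
(\pt-\Delta)\sigma\le(n-1)\sigma-\sigma^3,\qquad (\pt-\Delta)y^{-1}\ge-2y^{-3}.
\]
So $B(1+y^{-1})$, with $B^2=2(n-1)$, is a supersolution of the first inequality. It blows up at $y=0$. Hence $\sigma\le3B$ on $\{y\ge\frac12\}$.

By \eqref{e:kappa},
\[
(\pt-\Delta)(1-q)=\big(\sigma^2+2\sigma q-(n-1)(1-q^2)\big)q\le\sigma^2+2\sigma .
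\]
So on $\{y\ge\frac12\}$ the function $f=\sigma+1-q$ is bounded by a dimensional constant, vanishes at $t=0$, and satisfies $(\pt-\Delta)f\le Cf$. For every $\nu\ge0$, the function $C\exp(Ct+\nu^2t-\nu(y-\frac12))$ is an upper barrier. Minimizing over $\nu$ proves the lemma.
\end{proof}

\section{The model flow}\label{s:model}

\begin{prop}\label{p:model}
There is a complete doubly warped flow $g^*(t)$, $t\in(0,\infty)$, on $\RR^2\times\RR^m$ which satisfies the estimates of Lemmas \ref{l:signs}--\ref{l:gauss} with $\epsilon=0$. There is a radial function $r$, independent of $t$, such that $(r,\theta,z)$ maps the complement of the axis diffeomorphically onto $\RR\times S^1\times\RR^m$. For each $T$ there are constants $d_1$ and $C_j$ such that, if $t\le T$ and $r-\frac12\log t\ge d_1$, then
\begin{equation}\label{e:close}
|\nabla_{h_0}^j(g^*(t)-h_0)|_{h_0}\le C_j\exp\Big(-\frac{(r-\frac12\log t)^2}{20t}\Big).
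\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the limit.} For $t\ge1$, \eqref{e:width} together with $a\le b$ and $q\le1$ gives
\begin{equation}\label{e:blower}
b_0(t)\ge e^{-1}\,a|_{s=1}\ge c>0 .
\end{equation}
By Lemma \ref{l:position}, $b_0(1)$ is also bounded above. Reparametrize each $g_\epsilon$ so that the standard coordinates on $\RR^2$ are normal coordinates at time $1$. The Hessian of $b$ on $\RR^2$ is $b$ times a component of the curvature tensor. So Lemma \ref{l:curv} bounds $g_\epsilon(1)$ and its inverse in $C^\infty_{loc}$. By the flow equation, the same holds on compact time intervals in $(0,\infty)$. A subsequence converges to a complete flow $g^*$, and the estimates pass to the limit. For \eqref{e:W} and Lemma \ref{l:gauss} we use here that $b_0$ is uniformly small near $t=0$.

\emph{Step 2: the flow is almost stationary away from the cap.} Fix $T$, and put $d=\rho-\frac12\log t$. Apply Lemma \ref{l:gauss} with $\beta=\log(C_T\sqrt t)$. Where $d$ is large, $x$ and $q$ differ from $1$ by at most $C\exp(-(d-C)^2/4t)$. By \eqref{e:sec} and Lemma \ref{l:curv}, each of their $s$-derivatives is bounded there by a power of $t^{-1}$. Interpolating on unit intervals, we see that the $j$-th derivatives are bounded by $C_jt^{-N_j}\exp(-(d-C)^2/8t)$. The components of $\nabla^jE$ are polynomials in $x$, $q$ and their $s$-derivatives, which vanish when $x\equiv q\equiv1$. So there is $d_0\ge\log C_T$ such that
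\begin{equation}\label{e:small}
|x-1|+|q-1|+|\nabla^jE|\le C_je^{-d^2/10t}\qquad\text{if } d\ge d_0,\ t\le T .
\end{equation}
We enlarge $d_0$ so that $C_0Te^{-d_0^2/10T}\le\frac12$. As $|\pt\rho|\le|E|$, the value of $\rho$ at a fixed point then changes by at most $\frac12$ during any time interval on which $d\ge d_0$.

Suppose $d(P,t_1)\ge d_0+1$ for some $t_1\le T$. It follows that $d(P,t)\ge d_0+\frac12$ for all $t\le t_1$. Integrating \eqref{e:small} in time, we see that $g^*(t)$ converges smoothly near $P$ to a metric as $t\searrow0$. Moreover, $r(P)=\lim_{t\searrow0}\rho(P,t)$ satisfies $|r(P)-\rho(P,t)|\le\frac12$ for $t\le t_1$.

\emph{Step 3: the initial value.} Let $P$ be any point off the axis. Since $u\ge0$, the volume $\int_0^{s(P)}A\,ds$ is non-increasing in time. For $t\le1$, Lemmas \ref{l:signs} and \ref{l:area} bound it by
\begin{equation}\label{e:volume}
\int_0^{s(P)}A\,ds\le b^m\mu\le b^m(a+\lambda p)\le Cb^m(1+b),
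\end{equation}
evaluated at $P$. So $\rho(P,t)$ is bounded below as $t\searrow0$, and Step 2 applies to $P$. Hence $r$ and the limit metric are defined everywhere off the axis.

By \eqref{e:small} the limit metric has $x=q=1$. So $r$ is an arclength parameter and $w$ is constant. The function $r$ is unbounded above, because $\rho$ is. For each small $t_1$ there is a point with $d=d_0+1$ at time $t_1$, since $d\le d_0$ on the axis. At that point $r\le\frac12\log t_1+d_0+2$. So $r$ takes all real values. By \eqref{e:W} and Fatou's lemma, the constant $w$ is zero. Thus the limit metric is $h_0$.

Finally, suppose $r(P)-\frac12\log t\ge d_0+2$. By continuity, $d\ge d_0$ and $|\rho-r|\le\frac12$ hold at $P$ on all of $(0,t]$. Integrating \eqref{e:small} over $(0,t]$, inductively in $j$, we obtain \eqref{e:close} for large $d_1$.
\end{proof}

\section{Ricci flows out of hyperbolic manifolds}\label{s:glue}

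We use the notation of Subsection \ref{ss:dehn}. Each $\Gamma_i$ acts freely on $\RR^2\times\RR^m$ by isometries of $g^*(t)$. By means of the coordinate $r$ of Proposition \ref{p:model}, we identify the $i$-th filled cusp in $M$ with the quotient of $\{-\infty\le r\le r_i\}$. Let $\chi$ be a smooth cutoff function which is $1$ on $(-\infty,-1]$ and $0$ on $[-\frac12,\infty)$. Define
\[
\og(t)=\chi(r-r_i)\,g^*(t)+(1-\chi(r-r_i))\,h
\]
on the filled cusps, and $\og(t)=h$ on the rest of $M$. Put
\[
D(t)=\min_ir_i-1-\tfrac12\log t,\qquad F(t)=\exp\Big(-\frac{D(t)^2}{20t}\Big).
\]
Note that $D$ is decreasing, and that $F(t)=O(e^{-N/t})$ for every $N$ as $t\searrow0$.

\begin{prop}\label{p:glue}
For each $T$ there are constants $D_0$ and $C_j$, depending only on $n$, $T$ and $j$, with the following property. If $T'\le T$ and $D(T')\ge D_0$, then there is a flow
\[
g(t)=\phi_t^*(\og(t)+k(t)),\qquad t\in(0,T'],
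\]
on $M$ such that $|\on^jk|\le C_jF^{1/3}$. The diffeomorphisms $\phi_t$ converge to the identity in $C^\infty(M)$ as $t\searrow0$, at the rate $O(e^{-N/t})$ for every $N$.
\end{prop}

\begin{proof}
Both $h$ and $g^*(t)$ solve \eqref{e:flow}. So $Z=\pt\og+2E(\og)$ is supported in the collars $\{r_i-1\le r\le r_i\}$. If $D_0$ is large, Proposition \ref{p:model} gives
\[
|\on^j\overline{\Rm}|\le C_jt^{-2-j},\qquad |\on^jZ|\le C_jF\qquad\text{on } M\times(0,T'].
\]
For small $t_0>0$, solve \eqref{e:deturck} with $k(t_0)=0$. As long as $|k|\le\epsilon_n$, \eqref{e:k} shows that $f(t)=\max_M|k|$ satisfies
\[
f'\le C_*t^{-2}(f+F)
\]
in the sense of forward difference quotients, where $C_*=C_*(n,T)$. On the other hand,
\[
F'=\frac{D^2+D}{20t^2}\,F .
\]
Choose $D_0$ so large that $D_0^2>40C_*$ and $e^{-D_0^2/20T}<\epsilon_n$. Then $f\le F<\epsilon_n$ is preserved, and the solution exists on $[t_0,T']$.

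For $t\ge2t_0$, the interior estimates give $|\on^jk|\le C_jt^{-j}$. On a closed manifold every tensor satisfies $\|\on k\|_\infty^2\le C\|k\|_\infty\|\on^2k\|_\infty$ with a dimensional constant, as one sees by restricting to geodesics. Iterating this inequality, we get
\[
|\on^jk|\le C_jt^{-j}F^{1/2}\le C'_jF^{1/3}.
\]
Letting $t_0\to0$ along a subsequence, we obtain a solution of \eqref{e:deturck} on $(0,T']$ with these bounds.

Since $|\on^j\pt\og|\le C_jt^{-2-j}$, the $C^j$-norms defined by $\og(t)$ and by $\og(T')$ differ by a factor of at most $C_je^{C_j/t}$. So every $C^j$-norm of the vector field $V$, taken with respect to a fixed metric, is $O(e^{-N/t})$ for every $N$. We can therefore integrate $-V$ starting from $\phi_0=\mathrm{id}$. This gives the required diffeomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fill}]
Whatever the slopes are, $D(t)\to\infty$ as $t\searrow0$. So Proposition \ref{p:glue} applies with $T=1$ and some $T'>0$. The resulting flow has $|\Rm|\le Ct^{-2}$. By \eqref{e:close}, it converges to $h$ smoothly on compact subsets of $X$. Undoing the normalization preserves both properties.
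\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nonunique}]
In this proof $g(t)$, $t\in(0,T]$, is the unnormalized flow just constructed. Consider the open subset
\[
(X\times\{0\})\cup(M\times(0,T])
\]
of $M\times[0,T]$, with $g(0)=h$. Continue it by the singular Ricci flow of $(M,g(T))$, and call the resulting Ricci flow spacetime $\M$. For $t_0\in(0,T)$, the part $\M_{\ge t_0}$ is the singular Ricci flow of $(M,g(t_0))$.

We check Definition \ref{d:gsrf}. Property (1) is clear. Property (2) holds on $\M_{\ge t_0}$ with $t-t_0$ in place of $t$, and we let $t_0\to0$. Property (4) holds because $M$ is connected and the points of $X$ survive back to time $0$. For (5), the only new case is that of a worldline starting at some $P\in X$ at time $0$. For small $t$ the balls $B_t(P,A)$ lie in a fixed compact subset of $X$. So the curvature is bounded on them, and the condition is vacuous at small scales.

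For (3), it only remains to consider the backward worldlines of the points $P$ on the cores. We claim that $r_{\Rm}(P,t)\to0$ as $t\searrow0$. By Proposition \ref{p:glue}, the $\og(t)$-distance from $\phi_t(P)$ to $P$ tends to zero. So it suffices to prove the claim for the axis of the model flow. Suppose that $|\Rm|\le\ell^{-2}$ on $\{s\le\ell\}$ for a fixed $\ell>0$ and a sequence of times tending to zero. Then $a\ge\ell\sin1$ at $s=\ell$. But there $a\le b\le e^\ell b_0$, and $b_0\to0$. This contradiction proves the claim. So $\M$ is a generalized singular Ricci flow.

An isometry between two of these spacetimes preserves time and worldlines. So it restricts to an isometry of $X$ which extends to a diffeomorphism between the two fillings, and hence maps one set of slopes to the other. The isometry group of $X$ is finite, so we obtain infinitely many isometry classes.
\end{proof}

Each of these flows is a pointed limit of singular Ricci flows of closed manifolds, namely of $(M,g(t_0))$ as $t_0\to0$. So uniqueness cannot be restored by restricting to such limits.

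\section{Convergence for long slopes}\label{s:long}

In this section $n=3$, and flows are normalized. We first show that the model flow becomes almost hyperbolic in $L^2$, measured per unit length of its axis.

\begin{lem}\label{l:goodtime}
For the model flow, $I(t)=\int_0^\infty|E|^2A\,ds$ satisfies $\liminf_{t\to\infty}I(t)/b_0(t)=0$.
\end{lem}

\begin{proof}
We work with $t\ge1$. Then the curvature is uniformly bounded, so $|\pt\log b_0|\le C$. Also $b_0\ge c$ by \eqref{e:blower}. Put
\[
U(t)=\int_0^\infty uA\,ds,\qquad J(t)=\int_0^\infty(H-2)A\,ds=\lim_{P\to\infty}\Big(A(P)-2\int_0^{s(P)}A\,ds\Big).
\]
By \eqref{e:small} and $A\le e^{2\rho}$, these integrals converge and the boundary terms at infinity below vanish, locally uniformly in $t$. So \eqref{e:u} gives
\begin{equation}\label{e:UJ}
J'=2U\ge0,\qquad U'=2I-4U-\int_0^\infty u^2A\,ds\ge2I-CU .
\end{equation}

We claim that $J\le Cb_0$. Since $u\ge0$ and $S\ge H^2/2$, \eqref{e:scal} gives $2H_s+\frac32H^2\le6$. Hence $H\le2\coth(3s/2)$. For $s\ge1$ it follows that $H-2\le Ce^{-3s}$ and $A\le Ce^{2s}A|_{s=1}$. Also $\int_0^1HA\,ds=A|_{s=1}$. Thus $J\le CA|_{s=1}\le Cb_0$, by the curvature bound.

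Integrating \eqref{e:UJ}, we get
\[
2\int_1^{t}I\,dt'\le U(t'')+C(J(t'')-J(1))\qquad\text{for all } t''\ge t.
\]
Averaging over $t''\in[t,t+1]$ gives
\[
\int_1^tI\,dt'\le C(J(t+1)-J(1))\le Cb_0(t).
\]

Suppose the lemma is false. Then $\int_0^tb_0\,dt'\le C'b_0(t)$ for some $C'$ and all $t\ge1$. Since $b_0\ge c$, this forces $b_0(t)\to\infty$. On $\{s\le1\}$ we have $a\le C$, so $w\ge\log b_0-C$ there. Moreover $\int_0^1A\,ds\ge cb_0$ by \eqref{e:width}. Hence, for large $t$, \eqref{e:W} gives
\[
cb_0(\log b_0-C)\le\int_0^\infty wA\,ds\le\int_0^tb_0\,dt'\le C'b_0 .
\]
So $b_0$ is bounded, a contradiction.
\end{proof}

The next lemma is a version of the stability argument in \cite{Ye}. We include the proof because we need a constant that is independent of the diameter and the injectivity radius.

\begin{lem}\label{l:stable}
For each $K$ there is $\delta>0$ with the following property. Let $g(t)$, $t\in[T-1,T]$, be a flow on a closed 3-manifold with $|\Rm|\le K$. Suppose that at time $T$ every unit ball has volume at least $v$, and $\int|E|^2\,dV\le\delta v$. Then the flow exists for all $t\ge T$ and converges smoothly to a hyperbolic metric.
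\end{lem}

\begin{proof}
In dimension 3, the curvature tensor differs from that of constant curvature $-1$ by $O(|E|)$. So the equation $\pt E=\Delta_LE-4E$, where $\Delta_L$ is the Lichnerowicz Laplacian, becomes
\[
\pt E=\Delta E+2E-2ug+O(|E|^2).
\]
As in \cite{Koi}, integrating by parts and commuting derivatives gives
\[
\int|\nabla E|^2\ge\int\nabla_iE_{jl}\nabla_jE_{il}\ge\int\big(|\operatorname{div}E|^2+3|E|^2-u^2-C|E|^3\big).
\]
Hence there is a universal $\eta>0$ such that, whenever $|E|\le\eta$ everywhere,
\begin{equation}\label{e:decay}
\frac{d}{dt}\int|E|^2\le\int\big(-2|E|^2-2u^2+C|E|^3\big)\le-\int|E|^2 .
\end{equation}

Consider an interval $[T,t]$ on which $|E|\le\eta$ and $\frac12g(T)\le g\le2g(T)$. By Shi's estimates, all derivatives of the curvature are bounded there in terms of $K$. By volume comparison, balls of radius $\ell\le1$ have volume at least $c\ell^3v$. At any of these times, $|E|\ge\frac12\max|E|$ on some ball of radius $c\max|E|$. Therefore
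\[
\max|E|\le C\Big(v^{-1}\int|E|^2\Big)^{1/5}\le C\delta^{1/5}e^{-(t-T)/5},
\]
where we used \eqref{e:decay}. At $t=T$ this bound holds by hypothesis, without assuming $|E|\le\eta$. If $\delta$ is small, it strictly improves both conditions defining the interval. So they hold for all time. By interpolation all derivatives of $E$ decay exponentially, and $g(t)$ converges smoothly to a metric with $E=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:long}]
Choose $K$ so that $|\Rm|\le K-1$ for $h$ and for the model flow at times $t\ge1$. Let $\delta=\delta(K)$ be given by Lemma \ref{l:stable}. Let $\delta'>0$ be a small number, to be chosen in terms of $\delta$, $X$ and $\Lambda$. By Lemma \ref{l:goodtime}, there is $T\ge2$ with $I(T)\le\delta'b_0(T)$. Below, $c$ and $C$ depend only on $X$ and $\Lambda$, and we let $L\to\infty$ with $T$ fixed.

For large $L$, Proposition \ref{p:glue} applies with $T'=T$, and the flow has $|\Rm|\le K$ on $[T-1,T]$. Since $D(T)\ge\log L-O(1)$, the number $F(T)$ tends to zero faster than any power of $L$.

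Let $\omega_i$ be the area of $(S^1\times\RR)/\Gamma_i$ in the metric $d\theta^2+dz^2$. Then $\omega_i=e^{-2r_i}\operatorname{area}(T_i)$, so $cL^{-2}\le\omega_i\le CL^{-2}$. By \eqref{e:volume} and the monotonicity of volume, $\vol(M,\og(T))\le C$. Therefore, at time $T$,
\begin{equation}\label{e:upper}
\int_M|E|^2\,dV\le C\sum_i\omega_iI(T)+o(L^{-2})\le C\delta'L^{-2}b_0(T)+o(L^{-2}).
\end{equation}

We claim that every unit ball of $\og(T)$ has volume at least $cL^{-2}b_0(T)$. If its center lies outside the regions $\{r\le r_i-3\}$, then the ball is close to a ball in a fixed compact subset of $X$. So its volume is at least $c$, which suffices for large $L$.

Otherwise the ball lies in the part where $\og=g^*$, and $b\le2e^{r_i}$ on it. Consider a level torus of $s$ that meets the ball and has $s\ge\frac14$. It is flat and has area $\omega_iab$. Each of its points lies within distance $b\omega_i/2\pi\le C/L$ of a fixed meridian circle, which has length $2\pi a$. So the torus is covered by $C(1+a)$ intrinsic balls of radius $\frac12$. By homogeneity and \eqref{e:width}, every such ball has area at least
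\[
c\,\omega_i\,\frac{ab}{1+a}\ge cL^{-2}b_0(T).
\]
If the center is at distance $s_0$ from the core, we integrate this over $s\in[s_0+\frac14,s_0+\frac12]$. This proves the claim. By volume comparison it also holds for $g(T)$, with a smaller $c$.

Comparing the claim with \eqref{e:upper}, we see that Lemma \ref{l:stable} applies if $\delta'$ is chosen small and then $L$ is large. Undoing the normalization proves the theorem.
\end{proof}

\end{document}
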